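\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\K}{\mathrm{K}}
\newcommand{\hK}{\widehat{\mathrm{K}}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
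\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\title[Detecting $\alpha$ elements in algebraic K-theory]{Detecting $\alpha$ elements in the algebraic K-theory of commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suslin's theorem identifies the $K(1)$-local algebraic K-theory of an algebraically closed field of characteristic zero with $p$-adic complex K-theory. Ausoni and Rognes conjectured an analogue at higher heights: the $K(n+1)$-local algebraic K-theory of a suitable algebraic closure of height $n$ should be the Lubin--Tate spectrum $E_{n+1}$. We show that no commutative ring spectrum has this property, for any $n\ge 1$ and any prime. In fact, the $K(n+1)$-local algebraic K-theory of a commutative ring spectrum is either zero or detects every element of the stable stems with nonzero complex $e$-invariant. We also show that, when it is nonzero, it receives a ring map from $E_{n+1}^{hH}$ only if $H$ contains the norm one subgroup of the Morava stabilizer group. The proof uses the trace to circle homotopy fixed points, carried out equivariantly for the stabilizer groups of two adjacent heights.
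\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Lichtenbaum--Quillen conjecture computes the algebraic K-theory of a field by descent from its algebraic closure. Its starting point is the theorem of Suslin \cite{Sus83,Sus84} that the algebraic K-theory of an algebraically closed field $\overline F$ of characteristic zero agrees with $ku$ after $p$-completion. In chromatic terms,
\begin{equation}\label{eq:suslin}
L_{K(1)}\K(\overline F)\simeq KU_p=E_1 .
\end{equation}

One can read \eqref{eq:suslin} as a statement about the stable homotopy groups of spheres. The $\alpha$-family of Adams and Toda, which at odd primes lies in the image of the J-homomorphism \cite{Ada66}, is detected in $\K(\bQ)$. It lives in odd degrees, so it dies in $L_{K(1)}\K(\overline{\bQ})$. Thus the $\alpha$-family can be removed from algebraic K-theory by enlarging the ring.

Ausoni and Rognes \cite{AR08} proposed that the same picture holds at every height. We recall the form that Rognes gives in \cite[Conjecture 4.1(b)]{Rog14}. Let $e_n$ be the connective cover of the Lubin--Tate spectrum $E_n$. Consider the connected commutative $e_n$-algebras that are retracts of finite cell $e_n$-modules and are equipped with a map to a Galois extension of $E_n[1/p]$. Their $p$-completed colimit $\Omega_n$ is meant to play the role of the ring of all algebraic integers.

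\begin{conj}[Ausoni--Rognes]\label{conj}
For $n\ge 1$ there is an equivalence
\[ L_{K(n+1)}\K(\Omega_n)\simeq E_{n+1}. \]
Moreover, if $V$ is a finite spectrum of type $n+1$, then $V_*\K(\Omega_n)\cong V_*E_{n+1}$ in all sufficiently large degrees.
\end{conj}

The red-shift theorem \cite{BSY,LMMT24,CMNN24,Yua26} says that algebraic K-theory raises the height of a commutative ring spectrum by exactly one. Together with the chromatic Nullstellensatz \cite{BSY}, it gives ring maps from the algebraic K-theory of a height $n$ ring to a Lubin--Tate spectrum of height $n+1$. Conjecture \ref{conj} asks that such a map become a $K(n+1)$-local equivalence once the ring is large enough.

For small rings it is far from being one. At primes $p\ge 5$, the computations of Ausoni--Rognes \cite{AR02} and Ausoni \cite{Aus10} show that $\alpha_1$ is a $v_2$-periodic class in the mod $(p,v_1)$ algebraic K-theory of $\ell_p$ and of $ku_p$. Angelini-Knoll \cite{AK23} detects an infinite family of $\beta$ elements in $\K(\K(\bF_q))$. The conjecture predicts that all such classes disappear $K(n+1)$-locally over $\Omega_n$. Our main theorem says that the $\alpha$ elements never disappear.

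\begin{thm}\label{main}
Let $p$ be any prime, let $n\ge 1$, and let $R$ be a commutative ring spectrum with $L_{K(n)}R\ne 0$.
\begin{enumerate}
\item Every element of $\pi_{2m-1}S_{(p)}$ with nonzero complex $e$-invariant has nonzero image in $\pi_{2m-1}L_{K(n+1)}\K(R)$. In particular, for odd $p$ the unit map is injective on the $p$-primary image of $J$.
\item Let $V$ be a generalized Moore spectrum of type $n+1$ that is a homotopy commutative ring spectrum. Then $\alpha_1$ has nonzero image in $V_{2p-3}L_{K(n+1)}\K(R)$.
\end{enumerate}
\end{thm}

Here $\alpha_1=\eta$ when $p=2$. The following consequence does not depend on how $\Omega_n$ is constructed.

\begin{cor}\label{cor:false}
Conjecture \ref{conj} is false for every prime and every $n\ge 1$. There is no commutative ring spectrum $R$ for which $L_{K(n+1)}\K(R)$ is equivalent to $E_{n+1}$, even as a spectrum.
\end{cor}

It is then natural to ask how much of $E_{n+1}$ can be reached. Recall that $E_{n+1}$ is a Galois extension of the $K(n+1)$-local sphere, with group the extended Morava stabilizer group $\bG_{n+1}$. Let $\SL\subset\bG_{n+1}$ be the group of elements of reduced norm one in the central division algebra over $\bQ_p$ of invariant $1/(n+1)$.

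\begin{thm}\label{galois}
Let $p$ be any prime, let $n\ge1$, and let $R$ be a commutative ring spectrum with $L_{K(n+1)}\K(R)\neq 0$. If $H\subset \bG_{n+1}$ is a closed subgroup and there is a map of homotopy ring spectra
\[ E_{n+1}^{hH}\longrightarrow L_{K(n+1)}\K(R), \]
then $H$ contains $\SL$.
\end{thm}

This bound is attained, by the cyclotomic red-shift theorem of \cite{BMCSY25} (see Remark \ref{rem:sharp}). It also explains why \eqref{eq:suslin} is special: at height one the group $\SL$ is trivial.

Our method comes from Angelini-Knoll \cite{AK23}, who builds on \cite{AR02}. To detect a family in algebraic K-theory, he maps it by the multiplicative trace to the homotopy fixed points of a circle action. Since the family has low $BP$-Adams filtration, it then remains to show that explicit cocycles are not boundaries. He does this by computing the topological Hochschild homology of one specific ring.

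We need to treat all rings at once, so we use a different target for the trace. It is the one Yuan \cite{Yua26} introduced to prove red-shift for Lubin--Tate spectra: he maps the K-theory of the Tate construction $E_{n+1}^{tC_p}$ to a circle Tate construction, and reaches $E_n$ by Galois descent. Yuan's target is complex orientable, so the $\alpha$ elements vanish in it. However, the whole construction carries commuting actions of the stabilizer groups of heights $n$ and $n+1$, as in Torii's comparison of Morava E-theories \cite{Tor10}. We show that the action of $\SL$ cannot be absorbed by the smaller group, and that the cocycle of an $\alpha$ element is therefore not a boundary.

Ramzi \cite{Ram26} has recently shown that the K-theory of an algebraically closed rigid symmetric monoidal category of height $n$ also differs from $E_{n+1}$, because it vanishes $T(n+1)$-locally. His examples are not categories of modules over a ring. Our results in turn concern only commutative ring spectra. They say nothing about versions of Conjecture \ref{conj} in which $\Omega_n$ is replaced by a ``fraction field'' that is not a ring spectrum.

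\subsection{Conventions}
Fix a prime $p$ and an integer $n\ge 1$, and put $N=n+1$. A commutative ring spectrum is an $E_\infty$-ring. We write $S$ for the sphere spectrum, $\bT$ for the circle group, $\K$ for algebraic K-theory, and
\[ \hK(R)=L_{K(N)}\K(R). \]
Groups other than $\bT$ act as discrete groups, except in the notation $E_m^{hH}$ of \cite{DH04}.

We use freely that $T(i)$-equivalences are $K(i)$-equivalences, and that the converse holds for maps between $L_N$-local spectra.

We fix a generalized Moore spectrum $V$ with $BP_*V=BP_*/(p^{i_0},\dots,v_n^{i_n})$ that is a homotopy associative and commutative ring spectrum. Such spectra exist at all primes \cite{Dev92,Bur22}.

\section{Review of the tools}

\subsection{Lubin--Tate spectra}
For a perfect field $k$ of characteristic $p$, let $E_m(k)$ be the Lubin--Tate spectrum of the Honda formal group of height $m$ over $k$, and let $E_m=E_m(\bF_{p^m})$. Then
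\[ \pi_*E_m(k)=W(k)[[u_1,\dots,u_{m-1}]][u^{\pm1}],\qquad |u|=2, \]
with $v_j\equiv u_ju^{p^j-1}$ modulo $(p,u_1,\dots,u_{j-1})$ for $0<j<m$. This is a commutative algebra over the spherical Witt vectors $SW(k)$, functorially in the field and the formal group \cite{GH04,Lur18}.

Let $\cO_m$ be the maximal order in the division algebra of invariant $1/m$, with uniformizer $\Pi$. Put $\bS_m=\cO_m^\times$ and $\bG_m=\bS_m\rtimes\Gal(\bF_{p^m}/\bF_p)$. If $k\supset\bF_{p^m}$, then $\bS_m$ acts on $E_m(k)$ by $SW(k)$-algebra maps, and this action commutes with that of $\Aut(k/\bF_{p^m})$. The group $\bS_m$ is the semidirect product of the pro-$p$ group $1+\Pi\cO_m$ and the cyclic group $\mu_{p^m-1}$. We write $\SL^+=\SL\cap(1+\Pi\cO_N)$.

\begin{thm}[{\cite{DH04}, \cite[\S5.4]{Rog08}}]\label{thm:DH}
As $U$ ranges over the open normal subgroups of $\bS_m$, the maps
\[ L_{K(m)}SW(\bF_{p^m})\simeq E_m^{h\bS_m}\longrightarrow E_m^{hU} \]
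are $K(m)$-local $\bS_m/U$-Galois extensions, and $L_{K(m)}\colim_U E_m^{hU}\simeq E_m$. For an open subgroup $H\subset\bG_m$ there is a ring isomorphism
\[ \pi_0L_{K(m)}(E_m\wedge E_m^{hH})\cong \textstyle\prod_{\bG_m/H}\pi_0E_m, \]
under which the action of $\bG_m$ on the first smash factor permutes the factors by left translation.
\end{thm}

Let $\cT$ be Rezk's monad of power operations \cite{Rez09}. It acts naturally on $\pi_0$ of $K(m)$-local commutative $E_m(k)$-algebras. We need two results of Burklund--Schlank--Yuan: the chromatic Nullstellensatz, and the cofreeness of Lubin--Tate theory.

\begin{thm}[\cite{BSY}]\label{thm:BSY}
Let $m\ge1$.
\begin{enumerate}
\item A commutative ring spectrum $R$ with $L_{K(m)}R\neq0$ admits a map of commutative ring spectra to $E_m(k)$ for some algebraically closed field $k$.
\item Let $k\subset k'$ be perfect fields and let $Z$ be a $K(m)$-local commutative $E_m(k)$-algebra. Every $\pi_0E_m(k)$-algebra map $\rho\colon\pi_0Z\to k'$ lifts uniquely to a map of $\cT$-algebras $\tilde\rho\colon\pi_0Z\to\pi_0E_m(k')$.
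\end{enumerate}
\end{thm}

\begin{cor}\label{cor:lift}
In Theorem \ref{thm:BSY}(2), assume $k\supset\bF_{p^m}$ and let $g\in\bS_m$. Suppose that $g$ acts on the commutative ring spectrum $Z$ compatibly with its action on $E_m(k)$, that $g$ acts on $k'$ fixing $k$, and that $\rho g=g\rho$. Let $g$ act on $E_m(k')$ through both $\bS_m$ and $k'$. Then $\tilde\rho g=g\tilde\rho$.
\end{cor}

\begin{proof}
For an $E_m(k)$-algebra $B$, let $g^*B$ be its restriction along the automorphism $g$ of $E_m(k)$. The maps $g\colon Z\to g^*Z$ and $g\colon E_m(k')\to g^*E_m(k')$ are equivalences of $E_m(k)$-algebras. The monad $\cT$ is natural for automorphisms of $E_m(k)$, so $\tilde\rho$ is also a map of $\cT$-algebras $\pi_0g^*Z\to\pi_0g^*E_m(k')$. Hence $g^{-1}\tilde\rho g$ is a map of $\cT$-algebras lifting $\rho$, and uniqueness applies.
\end{proof}

We also recall two facts about the stabilizer group.

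\begin{thm}[{\cite{Rie70}; see also \cite[\S1.4]{PR94}}]\label{thm:riehm}
The commutator subgroup of $\SL$ is $\SL^+$.
\end{thm}

\begin{prop}[\cite{DH95}]\label{prop:torus}
Let $k\supset\bF_{p^N}$ be perfect and let $\sigma$ be the Frobenius. The canonical lift of the Honda formal group defines a surjection $\pi_0E_N(k)\to W(k)$ that is invariant under $W(\bF_{p^N})^\times\subset\bS_N$. Let $\fa$ be its kernel. An element $a\in W(\bF_{p^N})^\times$ acts on $\pi_2E_N(k)/\fa$ by $a^{-1}$, and $(\fa/\fa^2)[1/p]$ is the sum of the characters $\sigma^i(a)/a$ for $1\le i\le n$.
\end{prop}

The opposite convention for the action replaces $a$ by $a^{-1}$ throughout, which makes no difference below.

\subsection{Algebraic K-theory and the trace}
The first result is the purity theorem of Land--Mathew--Meier--Tamme, which builds on \cite{CMNN24}.

\begin{thm}[\cite{LMMT24}]\label{thm:purity}
A map of ring spectra that is both a $T(n)$-equivalence and a $T(N)$-equivalence induces a $T(N)$-equivalence on algebraic K-theory, and hence an equivalence on $\hK$.
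\end{thm}

\begin{cor}\label{cor:vanish}
If $R$ is a commutative ring spectrum with $L_{K(n)}R=0$, then $\hK(R)=0$.
\end{cor}

\begin{proof}
By Hahn's theorem \cite{Hah16} we also have $L_{K(N)}R=0$. A $K(i)$-acyclic ring spectrum is $T(i)$-acyclic, by the nilpotence theorem. So Theorem \ref{thm:purity} applies to the map $R\to0$.
\end{proof}

\begin{thm}[\cite{CMNN20}]\label{thm:descent}
Let $G$ be a finite group and let $A\to A'$ be a $G$-Galois extension of commutative ring spectra. If the transfer $\K_0(A')\otimes\bQ\to\K_0(A)\otimes\bQ$ is surjective, then $\hK(A)\to\hK(A')^{hG}$ is an equivalence.
\end{thm}

The hypothesis holds if $A'$ is a nonzero finite free $A$-module.

For a commutative ring spectrum $B$, the trace $\K(B)\to\THH(B)^{h\bT}$ is a natural map of commutative ring spectra \cite{BGT14,HSS17}. Moreover $\THH(B)=B\otimes\bT$ is the free commutative ring spectrum with $\bT$-action on $B$. If $B$ itself has a $\bT$-action, its identity therefore extends to an equivariant map $\THH(B)\to B$. We obtain a natural map of commutative ring spectra
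\begin{equation}\label{eq:trace}
\K(B)\longrightarrow\THH(B)^{h\bT}\longrightarrow B^{h\bT}.
\end{equation}

\subsection{The homotopy fixed point spectral sequence}
If a finite group $G$ acts on a $K(m)$-local spectrum $X$, then the norm $X_{hG}\to X^{hG}$ is a $K(m)$-equivalence \cite{HS96}. Consequently, homotopy fixed points for $G$ commute with $K(m)$-local relative smash products. We use the following form of Quillen's $F$-isomorphism theorem.

\begin{thm}[\cite{MNN19}]\label{thm:Fiso}
Let $G$ be a finite group and let $X$ be a homotopy commutative ring object in spectra with $G$-action. If $X^{tG}=0$, then the homotopy fixed point spectral sequence of $X$ has a horizontal vanishing line on some page, and every element of $(\pi_0X)^G$ has a positive power in the image of $\pi_0X^{hG}$.
\end{thm}

\section{Detecting $\alpha$ elements in the algebraic K-theory of Lubin--Tate spectra}

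Throughout this section $k$ is an algebraically closed field of characteristic $p$, and
\[ E=E_N(k),\qquad F=E_n(k). \]
We write $E_*=\pi_*E$ in the subscripted form $E_{2m}=\pi_{2m}E$ only for even degrees $2m$ attached to a stem, and otherwise write $\pi_0E$. Let $\fm=(p,u_1,\dots,u_n)$ be the maximal ideal of $\pi_0E$.

\subsection{The $e$-invariant as a cocycle}\label{sec:e}
Let $x\in\pi_{2m-1}S_{(p)}$ with $m>0$, and let $Cx$ be its cofiber. The $p$-local complex cobordism of $Cx$ is free on a class $a$ of degree $0$ that restricts to $1$ on the bottom cell, and the class $b$ of the top cell. The unit $S\to S_{\bQ}$ extends uniquely over $Cx$. This extension defines a rational class
\[ a-\varepsilon b,\qquad \varepsilon\in MU_{2m}\otimes\bQ. \]
The image of $\varepsilon$ in $MU_{2m}\otimes\bQ/\bZ_{(p)}$ is primitive, and it is the complex $e$-invariant of $x$. It is nonzero exactly when $x$ has $BP$-Adams filtration one. For $x=\alpha_1$ we may take $\varepsilon=v_1/p$, up to a unit.

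Choose a complex orientation of $E$, and use it to regard $a,b$ as classes in $E^*(Cx)$ and $\varepsilon$ as an element of $E_{2m}[1/p]$. The classes $b$ and $a-\varepsilon b$ come from the sphere, so they are fixed by $\bS_N$. Hence
\[ g(a)=a+c_x(g)\,b,\qquad\text{where } c_x(g)=g\varepsilon-\varepsilon\in E_{2m}. \]

\begin{lem}\label{lem:eps}
If $x$ has nonzero complex $e$-invariant, then $\varepsilon\notin E_{2m}$.
\end{lem}

\begin{proof}
The primitives in $MU_*/p$ form the ring $\bF_p[v_1]$ \cite[Chapter 4]{Rav86}. So some integer multiple of $\varepsilon$ is congruent to $v_1^j/p$ modulo $MU_*\otimes\bZ_{(p)}$. But $v_1^j\equiv u_1^ju^{j(p-1)}$ is not divisible by $p$ in $\pi_*E$.
\end{proof}

\begin{lem}\label{lem:boundary}
Let $Z$ be a homotopy commutative $E$-algebra on which $\bS_N$ acts by ring maps, compatibly with its action on $E$. Let $\iota\colon X\to Z$ be a map of ring spectra with $g\iota\simeq\iota$ for all $g\in\bS_N$. If $x$ maps to zero in $\pi_*X$, then there is an $f\in\pi_{2m}Z$ with
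\[ gf-f=-c_x(g)\qquad\text{for all }g\in\bS_N. \]
\end{lem}

\begin{proof}
The unit of $X$ extends over $Cx$. Composing with $\iota$ gives an invariant class in $Z^0(Cx)$ that restricts to $1$. The module $Z^*(Cx)$ is free on $a$ and $b$, so this class is $a+fb$ for some $f$. Its invariance is the stated equation.
\end{proof}

It therefore suffices to find such a $Z$ for $X=\hK(F)$, and to show that $c_x$ is not a boundary in $\pi_{2m}Z$.

\subsection{An equivariant trace}
Give $E$ the trivial $\bT$-action and define
\[ A=L_{K(n)}E^{tC_p},\qquad Y=L_{K(N)}E^{t\bT}. \]
The group $\bS_N$ acts on both by $SW(k)$-algebra maps, and $E\to Y$ is equivariant. Write $\pi_0E^{h\bT}=\pi_0E[[s]]$, where $s$ is a coordinate on the formal group of $E$.

\begin{lem}\label{lem:AY}
The spectra $A$ and $Y$ are even periodic. The rings $\pi_0A$ and $\pi_0Y$ are complete regular local rings with residue field $k((s))$, and with regular systems of parameters $(p,u_1,\dots,u_{n-1})$ and $(p,u_1,\dots,u_n)$ respectively. The action of $\bS_N$ on the residue field of $\pi_0Y$ is continuous, $k$-linear and faithful, and $g(s)\equiv s \bmod s^2$ for $g\in1+\Pi\cO_N$.
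\end{lem}

\begin{proof}
We have $\pi_0E^{t\bT}=\pi_0E[[s]][1/s]$, and $\pi_0Y$ is its $\fm$-adic completion. Modulo $\fm$, the group $\bS_N$ acts on $s$ through the automorphisms of the Honda formal group. This proves the claims about $Y$.

Next, $\pi_0E^{tC_p}=\pi_0E[[s]][1/s]/([p](s))$. This is flat over $\pi_0E$, since $\pi_0E[[s]]/([p](s))$ is finite free. Modulo $(p,u_1,\dots,u_{n-1})$ we have $[p](s)=s^{p^n}h$, where $h\in k[[u_n,s]]$ is congruent to a unit multiple of $u_n$ modulo $s$, and is nonzero modulo $u_n$. So $k[[u_n,s]]/(h)\cong k[[s]]$, and $u_n$ is nonzero in this ring. Thus $\pi_0E^{tC_p}/(p,u_1,\dots,u_{n-1})$ is the field $k((s))$, in which $u_n$ is invertible. It follows that $\pi_0A$ is the completion of $\pi_0E^{tC_p}$ at this maximal ideal.
\end{proof}

The next map is due to Yuan \cite{Yua26}. We recall its construction because we need its naturality.

\begin{prop}\label{prop:yuan}
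There is an $\bS_N$-equivariant map of commutative ring spectra $\hK(A)\to Y$.
\end{prop}

\begin{proof}
Let $e=\tau_{\ge0}E$. The ring spectrum $e^{tC_p}$ has a residual action of $\bT/C_p\cong\bT$, so \eqref{eq:trace} gives the second map in the diagram
\[ \K(A)\longleftarrow\K(e^{tC_p})\longrightarrow(e^{tC_p})^{h\bT}\longleftarrow e^{t\bT}\longrightarrow E^{t\bT}. \]
All four maps are natural for automorphisms of $E$. It suffices to show that the two maps pointing left are $K(N)$-equivalences. The map $e^{t\bT}\to(e^{tC_p})^{h\bT}$ is a $p$-completion, because $e$ is bounded below \cite[Lemma II.4.2]{NS18}.

For the other map, let $z$ be a complex orientation of $e$ and take $s=uz$. Then $\pi_*e^{tC_p}=\pi_0E[[s]][z^{\pm1}]/([p](z))$, so $E^{tC_p}\simeq e^{tC_p}[u^{-1}]$. The cofiber of $u$ on $e^{tC_p}$ is $(H\pi_0E)^{tC_p}$, which is an $H\bZ$-module. Hence $e^{tC_p}\to E^{tC_p}$ is a $T(i)$-equivalence for all $i\ge1$. The spectrum $E^{tC_p}$ is $L_N$-local and $K(N)$-acyclic, so $E^{tC_p}\to A$ is both a $T(n)$-equivalence and a $T(N)$-equivalence. Now apply Theorem \ref{thm:purity}.
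\end{proof}

We now bring in $F$. Let $\Lambda=L_{K(n)}SW(k)$. For an open normal subgroup $U\subset\bS_n$, put
\[ F_U=L_{K(n)}\big(E_n^{hU}\wedge_{SW(\bF_{p^n})}SW(k)\big),\qquad A_U=L_{K(n)}(A\wedge_\Lambda F_U). \]
By Theorem \ref{thm:DH}, the maps $\Lambda\to F_U$ and $A\to A_U$ are $K(n)$-local $\bS_n/U$-Galois extensions, and $L_{K(n)}\colim_UF_U\simeq F$. The group $\bS_N$ acts on $A_U$ through $A$. This action commutes with that of $\bS_n/U$, and $F_U\to A_U$ is equivariant for the trivial action of $\bS_N$ on $F_U$.

\begin{lem}\label{lem:free}
The $A$-module $A_U$ is free of rank $|\bS_n/U|$. Consequently $\hK(A)\simeq\hK(A_U)^{h(\bS_n/U)}$.
\end{lem}

\begin{proof}
Each $A_U$ is a nonzero $K(n)$-local ring, since its homotopy fixed points are $A$. So their colimit is not $K(n)$-acyclic. By Theorem \ref{thm:BSY}(1) there is a map $A\wedge_\Lambda F\to F'$ to a Lubin--Tate spectrum $F'$ of height $n$. Since $F'$ is an $F$-algebra, $L_{K(n)}(F'\wedge_AA_U)$ is a product of $|\bS_n/U|$ copies of $F'$.

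The ideal $I=(p,u_1,\dots,u_{n-1})$ defines the locus of height at least $n$. So its generators map to a regular system of parameters in $\pi_0F'$, and $\pi_0A\to\pi_0F'$ is faithfully flat. Let $A_U/I$ be the iterated cofiber of these generators on $A_U$. Then
\[ \pi_*(A_U/I)\otimes_{\pi_0A}\pi_0F'\cong\textstyle\prod_{\bS_n/U}\pi_*(F'/I). \]
Hence $\pi_1(A_U/I)=0$, and $\pi_0(A_U/I)$ is a $k((s))$-vector space of dimension $|\bS_n/U|$. As $A_U$ is $I$-complete, it is free of that rank.

It follows that $A\to A_U$ is a Galois extension without any localization of smash products. Theorem \ref{thm:descent} now applies.
\end{proof}

\begin{defin}\label{def:Z}
Using Proposition \ref{prop:yuan}, define $K(N)$-local commutative $Y$-algebras
\[ Z_U=L_{K(N)}\big(\hK(A_U)\wedge_{\hK(A)}Y\big),\qquad Z=L_{K(N)}\colim_UZ_U. \]
The group $\bS_N$ acts diagonally on $Z_U$, and this commutes with the $Y$-linear action of $\bS_n/U$.
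\end{defin}

\begin{prop}\label{prop:Z}
The map $E\to Z$ is $\bS_N$-equivariant, and $Y\simeq Z_U^{h(\bS_n/U)}$ for every $U$. There is a map of commutative ring spectra $\iota\colon\hK(F)\to Z$ with $g\iota\simeq\iota$ for all $g\in\bS_N$.
\end{prop}

\begin{proof}
The first claim holds by construction. The second follows from Lemma \ref{lem:free}, since homotopy fixed points for a finite group commute with $K(N)$-local base change.

The map $\colim_UF_U\to F$ is a $K(n)$-equivalence of $L_n$-local ring spectra. By Theorem \ref{thm:purity}, and since K-theory preserves filtered colimits, $\hK(F)$ is the $K(N)$-local colimit of the $\hK(F_U)$. Let $\iota$ be the colimit of the maps $\hK(F_U)\to\hK(A_U)\to Z_U$. These are equivariant for the trivial action of $\bS_N$ on their sources.
\end{proof}

\subsection{A point fixed by the norm one subgroup}
We do not compute $\pi_*Z$. Instead we find one residue field of $Z$ that is preserved by $\SL$. The following lemma compares the two heights.

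\begin{lem}\label{lem:group}
Let $G$ be a finite group whose order divides $p^j(p^n-1)$ for some $j$. Every homomorphism $\varphi\colon\bS_N\to G$ is trivial on $\SL$.
\end{lem}

\begin{proof}
Let $\omega$ generate $\mu_{p^N-1}\subset\bS_N$. The order of $\varphi(\omega)$ divides $\gcd(p^N-1,p^n-1)=p-1$. So $\varphi$ kills $\omega^{p-1}$, which generates $\SL\cap\mu_{p^N-1}$. Since $\SL$ is the product of this subgroup and $\SL^+$, we get $\varphi(\SL)=\varphi(\SL^+)$.

For each prime $\ell\neq p$, the $\ell$-th power map is surjective on the pro-$p$ group $\SL^+$. So the finite group $\varphi(\SL^+)$ is a $p$-group. It is perfect by Theorem \ref{thm:riehm}, and hence trivial.
\end{proof}

\begin{prop}\label{prop:point}
There is a perfect field $k'$, algebraic over $k((s))$, with an action of $\SL$ extending its action on $k((s))$, and there is an $\SL$-equivariant map of $\pi_0Y$-algebras
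\[ \rho\colon\pi_0(Z\wedge V)\longrightarrow k'. \]
\end{prop}

\begin{proof}
Let $G=\bS_n/U$ and $Q_U=\pi_0(Z_U\wedge V)$. Let $Q=\pi_0(Y\wedge V)$. By Lemma \ref{lem:AY}, the ring $Q$ is an Artinian local quotient of $\pi_0Y$ with residue field $k((s))$.

By Proposition \ref{prop:Z} we have $(Z_U\wedge V)^{hG}\simeq Y\wedge V$, so $Q_U\neq0$. The spectrum $Z_U^{tG}$ is $L_N$-local and $K(N)$-acyclic, and $V$ has type $N$, so $(Z_U\wedge V)^{tG}=0$. By Theorem \ref{thm:Fiso}, every element of $Q_U^G$ has a positive power in the image of $Q$. This has two consequences.

First, $Q_U$ is integral over $Q$, because it is integral over $Q_U^G$. Second, every element of $Q_U^G$ is nilpotent or a unit, so $Q_U^G$ has a single prime ideal. A finite group acts transitively on the primes lying over a given prime of the ring of invariants. Hence $\Spec Q_U$ is a transitive $G$-set.

The action of $\bS_N$ on $\Spec Q_U$ commutes with that of $G$. The automorphism group of a transitive $G$-set is a subquotient of $G$, and the order of $G$ divides $p^j(p^n-1)$ for some $j$. By Lemma \ref{lem:group}, the group $\SL$ fixes every prime of $Q_U$.

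Finally, $\colim_UZ_U$ is $L_N$-local, so smashing it with $V$ gives $Z\wedge V$. Thus $\pi_0(Z\wedge V)=\colim_UQ_U$. This ring is nonzero and integral over $Q$. Any prime $\fq$ of it is determined by its preimages in the $Q_U$, so it is preserved by $\SL$. Let $k'$ be the perfect closure of the residue field at $\fq$.
\end{proof}

Fix $k'$ and $\rho$ from now on. The next lemma shows that $k'$ contributes no new boundaries.

\begin{lem}\label{lem:field}
Let $\gamma\in\SL^+$ have infinite order. Every finite-dimensional $\gamma$-stable $k$-subspace of $k'$ is contained in $k$.
\end{lem}

\begin{proof}
We first show that the fixed field of $\gamma^r$ in $k'$ is $k$, for every $r\ge1$. If $\gamma^r$ fixed a nonconstant element of $k((s))$, it would fix a nonzero element $w$ of positive valuation, and by continuity all of $k((w))$. Since $k((s))$ is finite over $k((w))$, the automorphism $\gamma^r$ would have finite order. This contradicts faithfulness. Now if $f\in k'$ is fixed by $\gamma^r$, then so are the coefficients of its minimal polynomial over $k((s))$. So $f$ is algebraic over $k$, and hence lies in $k$.

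Next suppose that $\gamma f=\lambda f$ with $\lambda\in k$ and $f\neq0$. Let $d$ be the degree and $c$ the constant term of the minimal polynomial of $f$ over $k((s))$. Then $\gamma(c)=\lambda^dc$. But $\gamma(c)/c\equiv1\bmod s$, because $\gamma(s)\equiv s\bmod s^2$. So $\lambda^d=1$.

Thus all eigenvalues of $\gamma$ on a finite-dimensional stable subspace are roots of unity. In characteristic $p$ this implies that some $\gamma^r$ acts trivially on that subspace, which then lies in $k$.
\end{proof}

Such elements $\gamma$ exist, since $\SL^+$ is a $p$-adic Lie group of dimension $N^2-1>0$.

\subsection{Detecting $\alpha$ elements in the trace target}
One more input is needed: there are no invariants in positive degrees.

\begin{lem}\label{lem:noinv}
If $m>0$, then $E_{2m}[1/p]$ has no nonzero $\SL$-invariant element.
\end{lem}

\begin{proof}
Let $C\subset W(\bF_{p^N})^\times$ be the subgroup of elements of norm one, so that $C\subset\SL$. Let $\fa$ be as in Proposition \ref{prop:torus}. The quotients $\fa^dE_{2m}/\fa^{d+1}E_{2m}$ are free over $W(k)$, and $\bigcap_d\fa^d=0$. So it suffices to show that $C$ has no invariants in these quotients after inverting $p$. Each is then a sum of characters
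\[ a\longmapsto\prod_{i=0}^n\sigma^i(a)^{c_i},\qquad c_0=-m-d,\quad c_1,\dots,c_n\ge0,\quad c_1+\dots+c_n=d. \]
Suppose such a character is trivial on $C$. Differentiating, $\sum_ic_i\sigma^i$ vanishes on the elements of trace zero. It is then a multiple of the trace, so all the $c_i$ are equal, by the linear independence of the $\sigma^i$. This is impossible, because $c_0<0\le c_1$.
\end{proof}

\begin{thm}\label{thm:LT}
Theorem \ref{main} holds for $R=F$.
\end{thm}

\begin{proof}
We assume that the element in question dies, and apply Lemma \ref{lem:boundary} to write its cocycle as a boundary. We then move this equation from $Z$ to a Lubin--Tate ring over $k'$, and from there down to $\pi_*E$, where it has no solution. Fix $\gamma\in\SL^+$ of infinite order. There are four steps; the first three prove part (1) and the last proves part (2).

\begin{enumerate}
\item[1.] \emph{Passing to $k'$.} Let $x\in\pi_{2m-1}S_{(p)}$ map to zero in $\pi_*\hK(F)$. By Proposition \ref{prop:Z} and Lemma \ref{lem:boundary}, the cocycle $c_x$ is a boundary in $\pi_{2m}Z$.

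Let $E'=E_N(k')$, with $\SL$ acting through both $\bS_N$ and $k'$. By Theorem \ref{thm:BSY}(2) and Corollary \ref{cor:lift}, the composite $\pi_0Z\to\pi_0(Z\wedge V)\to k'$ lifts to an $\SL$-equivariant map of $\pi_0E$-algebras $\pi_0Z\to\pi_0E'$. Tensoring over $\pi_0E$ with $E_{2m}$ gives an equivariant map $\pi_{2m}Z\to E'_{2m}$ that is the identity on $E_{2m}$. So there is an $f\in E'_{2m}$ with
\begin{equation}\label{eq:cob}
gf-f=-c_x(g)\in E_{2m}\qquad\text{for all }g\in\SL.
\end{equation}

\item[2.] \emph{The element $f$ lies in $E_{2m}$.} Put $M_j=\fm^jE_{2m}/\fm^{j+1}E_{2m}$, a finite-dimensional $k$-vector space. Then
\[ \fm^jE'_{2m}/\fm^{j+1}E'_{2m}\cong k'\otimes_kM_j \]
with the diagonal action. In particular $E_{2m}\cap\fm^jE'_{2m}=\fm^jE_{2m}$. Since $E_{2m}$ is $\fm$-adically complete, it is enough to show that $f\in E_{2m}+\fm^jE'_{2m}$ for every $j$.

This is clear for $j=0$. Suppose it holds for $j$, and write $f=f'+f''$ with $f'\in E_{2m}$ and $f''\in\fm^jE'_{2m}$. By \eqref{eq:cob},
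\[ \gamma f''-f''\in E_{2m}\cap\fm^jE'_{2m}=\fm^jE_{2m}. \]
Choose a basis $(b_i)$ of $M_j$, and let $\sum_if_i\otimes b_i$ be the class of $f''$. Then
\[ \sum_i\gamma(f_i)\otimes\gamma(b_i)-\sum_if_i\otimes b_i\in k\otimes_kM_j. \]
Since the $\gamma(b_i)$ also form a basis, each $\gamma(f_i)$ is a $k$-linear combination of $1$ and the $f_l$. So the span of $1$ and the $f_l$ is $\gamma$-stable, and by Lemma \ref{lem:field} every $f_i$ lies in $k$. This gives the claim for $j+1$.

\item[3.] \emph{The $e$-invariant vanishes.} Recall that $c_x(g)=g\varepsilon-\varepsilon$. By \eqref{eq:cob} and Step 2, the element $f+\varepsilon\in E_{2m}[1/p]$ is $\SL$-invariant. By Lemma \ref{lem:noinv} it is zero. So $\varepsilon=-f\in E_{2m}$, and $x$ has trivial complex $e$-invariant by Lemma \ref{lem:eps}.

\item[4.] \emph{The class $\alpha_1$ modulo $V$.} Let $x=\alpha_1$. Up to a unit, $c_x(g)=(gv_1-v_1)/p$ is the value at $g$ of $t_1\in BP_*BP$. Modulo $\fm$, the function $t_1$ on $1+\Pi\cO_N$ reads off the coefficient of $\Pi$ \cite[Chapter 6]{Rav86}. So $c_x(g)\not\equiv0\bmod\fm$ whenever $g\in1+\Pi\cO_N$ and $g\not\equiv1\bmod\Pi^2$. There is such a $g$ in $\SL^+$. Indeed, the reduced norm maps $1+pW(\bF_{p^N})$ onto $1+p\bZ_p$, so we can multiply $1+\Pi$ by an element of $1+pW(\bF_{p^N})\subset1+\Pi^2\cO_N$ to make its norm one.

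Suppose $\alpha_1$ maps to zero in $\pi_*(\hK(F)\wedge V)$. Apply Lemma \ref{lem:boundary} to $\iota\wedge V$, and write the resulting element as $f_0u^{p-1}$ with $f_0\in\pi_0(Z\wedge V)$. Put $\bar f=\rho(f_0)\in k'$. Elements $g\in\SL^+$ fix $u$ modulo $\fm$, so
\[ g\bar f-\bar f=-c_x(g)u^{1-p}\bmod\fm\qquad\text{for all }g\in\SL^+. \]
The right-hand side lies in $k$. So the span of $1$ and $\bar f$ is $\gamma$-stable, and $\bar f\in k$ by Lemma \ref{lem:field}. Then $c_x(g)\equiv0\bmod\fm$ for all $g\in\SL^+$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\subsection{Detecting $\alpha$ elements in algebraic K-theory}
We now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{thm:BSY}(1), there is a map of commutative ring spectra $R\to F=E_n(k)$ for some algebraically closed field $k$. The unit of $\hK(F)$ factors through $\hK(R)$, so the result follows from Theorem \ref{thm:LT}. For odd $p$, the complex $e$-invariant is injective on the $p$-primary image of $J$ \cite{Ada66}.
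\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:false}]
If $L_{K(n)}R=0$, then $\hK(R)=0$ by Corollary \ref{cor:vanish}. Otherwise $\pi_{2p-3}\hK(R)\neq0$ by Theorem \ref{main}. The spectrum $E_{n+1}$ is nonzero and has homotopy only in even degrees, so it is not equivalent to $\hK(R)$ in either case.
\end{proof}

The second assertion of Conjecture \ref{conj} fails as well, since $V_*E_{n+1}$ is concentrated in even degrees.

\begin{cor}
If $R$ is a commutative ring spectrum with $L_{K(n)}R\ne0$, then $V_*\K(R)$ is nonzero in infinitely many odd degrees.
\end{cor}

\begin{proof}
A $v_N$-self map $v$ of $V$ has positive even degree and acts invertibly on $V_*\hK(R)$. By Theorem \ref{main}(2), the classes $v^j\alpha_1\in V_*\K(R)$ are nonzero for all $j\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{galois}]
By Corollary \ref{cor:vanish} and Theorem \ref{thm:BSY}(1), we may assume that $R=F$. A closed subgroup $H$ is the intersection of the open subgroups $H'$ containing it, and there are ring maps $E_N^{hH'}\to E_N^{hH}$. So we may also assume that $H$ is open.

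Composing the given map with $\iota$, we obtain a ring map $E_N^{hH}\to Z$ that is $\bS_N$-invariant up to homotopy. Multiply it by the equivariant map $E_N\to E\to Z$. By Theorem \ref{thm:DH} and Proposition \ref{prop:point}, this gives an $\SL$-equivariant ring homomorphism
\[ \textstyle\prod_{\bG_N/H}\pi_0E_N\cong\pi_0L_{K(N)}(E_N\wedge E_N^{hH})\longrightarrow\pi_0Z\longrightarrow k'. \]
Exactly one of the idempotents indexed by $\bG_N/H$ has nonzero image in the field $k'$. The corresponding coset is fixed by $\SL$, so $\SL$ lies in a conjugate of $H$. As $\SL$ is normal in $\bG_N$, it lies in $H$.
\end{proof}

Theorem \ref{main} also rules out the orientations that one expects of a form of elliptic cohomology.

\begin{cor}
Let $R$ be a commutative ring spectrum with $L_{K(n)}R\neq0$. For no $r$ does the unit $S\to L_{K(n+1)}\K(R)$ extend over the Thom spectrum $MO\langle r\rangle$. In particular, $L_{K(n+1)}\K(R)$ has no complex orientation and no string orientation.
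\end{cor}

\begin{proof}
Choose a positive multiple $j$ of $8(p-1)$ with $j\ge r$. Let $x\in\pi_{j-1}S$ be the image under $J$ of a generator of $\pi_jBO$. This generator lifts to $BO\langle r\rangle$, and its Thom spectrum is $Cx$. So $x$ maps to zero in $\pi_*MO\langle r\rangle$. But $x$ has nonzero $p$-local complex $e$-invariant \cite{Ada66}, so Theorem \ref{main}(1) applies. A complex orientation is excluded because $\alpha_1$ maps to zero in $\pi_*MU$.
\end{proof}

\begin{rem}\label{rem:sharp}
The group $\SL$ in Theorem \ref{galois} cannot be replaced by a larger subgroup of $\bS_N$. Ben-Moshe--Carmeli--Schlank--Yanovski \cite{BMCSY25} prove that $T(N)$-local K-theory carries the $p$-power cyclotomic extensions of height $n$ to those of height $N$. The cyclotomic extension of $R=E_n(\overline{\bF}_p)$ admits a retraction to $R$. So $\hK(R)$ receives a ring map from the cyclotomic extension of the $K(N)$-local sphere. By \cite{CSY24}, this extension is $E_N^{hH}$ for a closed subgroup $H$ with $H\cap\bS_N=\SL$.

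Thus, among the extensions of $E_N^{h\bS_N}$ inside $E_N$, only those cut out by the reduced norm can split over the K-theory of a commutative ring spectrum. At height one every extension is of this kind, as Suslin's theorem requires.
\end{rem}

\begin{thebibliography}{BMCSY25}

\bibitem[Ada66]{Ada66} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5} (1966).

\bibitem[AK23]{AK23} G. Angelini-Knoll, \emph{Detecting $\beta$ elements in iterated algebraic K-theory}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem[AR02]{AR02} C. Ausoni and J. Rognes, \emph{Algebraic K-theory of topological K-theory}, Acta Math. \textbf{188} (2002).

\bibitem[AR08]{AR08} C. Ausoni and J. Rognes, \emph{The chromatic red-shift in algebraic K-theory}, in Guido's book of conjectures, Enseign. Math. (2) \textbf{54} (2008).

\bibitem[Aus10]{Aus10} C. Ausoni, \emph{On the algebraic K-theory of the complex K-theory spectrum}, Invent. Math. \textbf{180} (2010).

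\bibitem[BGT14]{BGT14} A. Blumberg, D. Gepner and G. Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. \textbf{260} (2014).

\bibitem[BMCSY25]{BMCSY25} S. Ben-Moshe, S. Carmeli, T. Schlank and L. Yanovski, \emph{Descent and cyclotomic redshift for chromatically localized algebraic K-theory}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem[BSY]{BSY} R. Burklund, T. Schlank and A. Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem[Bur22]{Bur22} R. Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

\bibitem[CMNN20]{CMNN20} D. Clausen, A. Mathew, N. Naumann and J. Noel, \emph{Descent in algebraic K-theory and a conjecture of Ausoni--Rognes}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem[CMNN24]{CMNN24} D. Clausen, A. Mathew, N. Naumann and J. Noel, \emph{Descent and vanishing in chromatic algebraic K-theory via group actions on ring spectra}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024).

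\bibitem[CSY24]{CSY24} S. Carmeli, T. Schlank and L. Yanovski, \emph{Chromatic cyclotomic extensions}, Geom. Topol. \textbf{28} (2024).

\bibitem[Dev92]{Dev92} E. Devinatz, \emph{Small ring spectra}, J. Pure Appl. Algebra \textbf{81} (1992).

\bibitem[DH95]{DH95} E. Devinatz and M. Hopkins, \emph{The action of the Morava stabilizer group on the Lubin--Tate moduli space of lifts}, Amer. J. Math. \textbf{117} (1995).

\bibitem[DH04]{DH04} E. Devinatz and M. Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology \textbf{43} (2004).

\bibitem[GH04]{GH04} P. Goerss and M. Hopkins, \emph{Moduli spaces of commutative ring spectra}, in Structured ring spectra, London Math. Soc. Lecture Note Ser. \textbf{315} (2004).

\bibitem[Hah16]{Hah16} J. Hahn, \emph{On the Bousfield classes of $H_\infty$-ring spectra}, arXiv:1612.04386.

\bibitem[HS96]{HS96} M. Hovey and H. Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. \textbf{124} (1996).

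\bibitem[HSS17]{HSS17} M. Hoyois, S. Scherotzke and N. Sibilla, \emph{Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. \textbf{309} (2017).

\bibitem[LMMT24]{LMMT24} M. Land, A. Mathew, L. Meier and G. Tamme, \emph{Purity in chromatically localized algebraic K-theory}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem[Lur18]{Lur18} J. Lurie, \emph{Elliptic cohomology II: Orientations}, preprint (2018).

\bibitem[MNN19]{MNN19} A. Mathew, N. Naumann and J. Noel, \emph{Derived induction and restriction theory}, Geom. Topol. \textbf{23} (2019).

\bibitem[NS18]{NS18} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018).

\bibitem[PR94]{PR94} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Ram26]{Ram26} M. Ramzi, \emph{Chromatic noshift}, arXiv:2604.01863.

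\bibitem[Rav86]{Rav86} D. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem[Rez09]{Rez09} C. Rezk, \emph{The congruence criterion for power operations in Morava E-theory}, Homology Homotopy Appl. \textbf{11} (2009).

\bibitem[Rie70]{Rie70} C. Riehm, \emph{The norm 1 group of a $\mathfrak p$-adic division algebra}, Amer. J. Math. \textbf{92} (1970).

\bibitem[Rog08]{Rog08} J. Rognes, \emph{Galois extensions of structured ring spectra}, Mem. Amer. Math. Soc. \textbf{192} (2008).

\bibitem[Rog14]{Rog14} J. Rognes, \emph{Chromatic redshift}, arXiv:1403.4838.

\bibitem[Sus83]{Sus83} A. Suslin, \emph{On the K-theory of algebraically closed fields}, Invent. Math. \textbf{73} (1983).

\bibitem[Sus84]{Sus84} A. Suslin, \emph{On the K-theory of local fields}, J. Pure Appl. Algebra \textbf{34} (1984).

\bibitem[Tor10]{Tor10} T. Torii, \emph{Comparison of Morava E-theories}, Math. Z. \textbf{266} (2010).

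\bibitem[Yua26]{Yua26} A. Yuan, \emph{Examples of chromatic redshift in algebraic K-theory}, J. Eur. Math. Soc. \textbf{28} (2026), 3453--3473.

\end{thebibliography}
\end{document}
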